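\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\ev{{\mathrm E}}
\newcommand\pr{{\mathrm P}}
\newcommand\one{{\mathbf 1}}
\newcommand\mm{{\mathfrak m}}
\newcommand\ww{{\mathfrak w}}
\newcommand\G{{\mathfrak G}}
\newcommand\D{{\mathfrak D}}
\newcommand\KK{{\mathcal K}}
\newcommand\eps{\varepsilon}

\title{Sparse models and random operators for products of Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a sparse matrix model, built from independent chi variables, for the singular values of a product of any number of real, complex or quaternion Gaussian matrices. The model is defined for all $\beta>0$, allows for a spike, and is equivalent to the Dumitriu-Edelman bidiagonal model when there is one factor. Three limit theorems follow, each for every $\beta$. The hard edge of a product of $M$ factors is the spectrum of a random differential operator of order $M+1$, and its smallest eigenvalue is described by a Riccati diffusion. When $M$ is comparable to the dimension $N$, the top of the spectrum is governed by a delay equation with Brownian coefficient. Whenever $M/N\to0$, the largest singular value has Tracy-Widom($\beta$) fluctuations. The limit laws in question had been computed for complex matrices by determinantal methods, which are not available in the real case.
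\end{abstract}

\section{Introduction}

The random operator approach to sample covariance matrices rests on one fact: as far as its singular values are concerned, a Gaussian matrix $X$ can be traded for a bidiagonal matrix with independent entries \cite{DE}. The entries depend on the underlying field only through a parameter $\beta=1,2,4$, which can then be given any positive value. Continuum limits of this matrix, proposed in \cite{ES}, yield the Stochastic Airy Operator at the soft edge \cite{RRV,LVX} and a diffusion generator at the hard edge \cite{RR1}. A version of the reduction survives a finite rank change in the population covariance. That is how Bloemendal and Vir\'ag \cite{BV1,BV2} and Ram\'irez and Rider \cite{RR2} obtained the spiked laws at the two edges.

The reduction breaks down when the population differs from the identity in full rank. A basic example is a population which is itself a sample covariance matrix. Iterating this leads to $YY^\dagger$ with
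\begin{equation}\label{Y}
Y=X_1X_2\cdots X_M ,
\end{equation}
where the $X_j$ are independent $n_{j-1}\times n_j$ matrices of independent real, complex or quaternion Gaussians with $\ev|g|^2=1$. Householder reflections make all the factors triangular, but they do not make them all sparse.

For complex entries the singular values of \eqref{Y} form a determinantal process \cite{AIK}, and their local limits are known. At fixed $M$ the hard edge is given by the Meijer $G$-kernel of Kuijlaars and Zhang \cite{KZ}, and the soft edge by the Airy kernel \cite{LWZ}. When $M$ grows with the dimension $N$, there is a transition at $M\asymp N$ from Tracy-Widom to Gaussian fluctuations, through a new family of critical laws \cite{ABK,LWW,Ahn2}. These results come from group integrals which can be evaluated only at $\beta=2$. For real entries there are results on the regime $M\gg N$ \cite{HP} and on the image of a single vector when $M\asymp N$ \cite{HN}. Products at general $\beta$ were introduced by Gorin and Marcus \cite{GM} through Jack polynomials, and their global fluctuations were studied by Ahn \cite{Ahn1}. To our knowledge, neither the hard edge laws nor the critical laws had been described for $\beta\ne2$, and no sparse model or limit operator was known for any $\beta$ once $M>1$.

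We show here that a sparse model exists. The rest of the introduction describes (i) the model, (ii) the hard edge operator, (iii) its Riccati diffusion, and (iv) the top of the spectrum for long products.

\subsection*{The matrix model}

Put $K=M+1$ and $N=\min_j n_j$. List the dimensions cyclically, lowering them by one on each pass:
$$
\theta_0,\theta_1,\theta_2,\dots\ =\ n_0,\ n_1,\ \dots,\ n_M,\ n_0-1,\ n_1-1,\ \dots,\ n_M-1,\ n_0-2,\ \dots
$$
Thus $\theta_{i+K}=\theta_i-1$. Define $L$ by requiring that $\theta_{L+M}$ be the first zero in the list. For $\beta>0$ take independent variables
\begin{equation}\label{gamma}
\gamma_i\sim\tfrac1\beta\chi^2_{\beta\theta_i},\quad 1\le i<L+M,\qquad\mbox{and set}\quad \alpha_i=\gamma_i\gamma_{i+1}\cdots\gamma_{i+M-1},\quad 1\le i\le L.
\end{equation}
The model is the square matrix $A$ of size $L+M$ whose only nonzero entries are
$$
A_{i+1,i}=1,\qquad A_{i,i+M}=\alpha_i .
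$$
Each simple cycle in the graph of $A$ makes one step up and $M$ steps down. Hence $\det(I-xA)=P(-x^{K})$, where
\begin{equation}\label{P}
P(z)=\sum_{k\ge0}z^k\sum_{\substack{1\le i_1<\dots<i_k\le L\\ i_{j+1}-i_j>M}}\alpha_{i_1}\cdots\alpha_{i_k}
\end{equation}
is the partition function of a gas of hard rods. For $\sigma>0$, let $P^\sigma$ be the same polynomial with $\sigma\alpha_1$ in place of $\alpha_1$.

We write $J_\mu$ for the Jack symmetric function of parameter $2/\beta$, normalized so that the coefficient of $p_1^{|\mu|}$ is one. Then $J_\mu(1^n)=\prod_{(i,j)\in\mu}(n-(i-1)+\frac2\beta(j-1))$, see \cite[VI.10]{Mac}.

\begin{theorem}\label{thm:model}
For every $\beta>0$, $P^\sigma(z)=\prod_{j=1}^N(1+z\lambda_j)$ with all $\lambda_j>0$.

(a) If $\beta=1,2$ or $4$, then $\{\lambda_j\}$ has the law of the nonzero eigenvalues of $\Sigma^{1/2}YY^\dagger\Sigma^{1/2}$, where $\Sigma=\sigma\oplus I_{n_0-1}$.

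(b) If $\beta>0$ and $\sigma=1$, then for every partition $\mu$,
\begin{equation}\label{jack}
\ev J_\mu(\lambda_1,\dots,\lambda_N)=\prod_{j=0}^M J_\mu(1^{n_j}).
\end{equation}
\end{theorem}

At $M=1$, $P$ is the characteristic polynomial of the bidiagonal model of \cite{DE}. In general about $(M+1)N$ independent variables replace the $MN^2$ or more Gaussians in \eqref{Y}. Formula \eqref{jack} is the rule by which \cite{GM} extends matrix multiplication to all $\beta$, here applied to $M$ Laguerre ensembles. We therefore call $\{\lambda_j\}$ the \emph{$\beta$-product ensemble} with spike $\sigma$.

The shape of \eqref{gamma} has precedents. With the $\gamma_i$ replaced by deterministic arithmetic progressions, such $\alpha_i$ are the coefficients of the branched continued fractions for ${}_{M+1}F_0$ in \cite{PSZ}. The passage from $\gamma$ to $\alpha$ is also the Miura map between two of Bogoyavlensky's lattices \cite{Bog}, whose Lax matrices with identically distributed entries appear in \cite{GGGM}. The proof of Theorem \ref{thm:model}, given in Section \ref{sec:model}, does not reduce $Y$ to $A$ by any change of basis. It uses a discrete time step of the Bogoyavlensky lattice to show that the spectral weights of $A$ are Dirichlet distributed.

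\subsection*{The hard edge operator}

Fix $M$, and let $n_0=N$ and $n_j=N+a_j$. The model makes sense for all real $a_1,\dots,a_M>-1$. Formula \eqref{jack} persists, because both sides are polynomials in the $a_j$.

Given independent standard Brownian motions $b_0,\dots,b_M$, set $V_0=0$ and
$$
V_j(t)=-a_jt+\sqrt{2/\beta}\,\bigl(b_j(t)-b_0(t)\bigr),\qquad j=1,\dots,M.
$$
For $c\in(0,\infty]$ define measures on $[0,\infty)$ by
\begin{equation}\label{measures}
\mm_j(dt)=e^{V_j(t)-V_{j+1}(t)}dt+\frac{\one_{j=0}}{c}\,\delta_0(dt)\quad(0\le j<M),\qquad \mm_M(dt)=e^{V_M(t)-t}dt,
\end{equation}
and let
\begin{equation}\label{G}
(\G f)(t)=\int_{[0,t]}\mm_0(dt_0)\int_{t_0}^\infty\mm_1(dt_1)\cdots\int_{t_{M-1}}^\infty\mm_M(dt_M)\,f(t_M).
\end{equation}

\begin{theorem}\label{thm:hard}
Let $\beta>0$, $a_1,\dots,a_M>-1$ and $c\in(0,\infty]$. Almost surely $\G$ is a compact operator on bounded functions, and the values of $\Lambda$ for which $f=\Lambda\G f$ has a nonzero solution form a sequence $0<\Lambda_0\le\Lambda_1\le\cdots\to\infty$. If $N\to\infty$ and $N\sigma\to c$, then the points $N\lambda_j$ of the $\beta$-product ensemble, in increasing order, converge to $\{\Lambda_k\}$ in finite dimensional distributions.
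\end{theorem}

Here and in Theorem \ref{thm:critical}, eigenvalues are repeated according to their order as zeros of the characteristic function \eqref{Z} below. Formally $\G$ inverts
$$
(-1)^Me^{t}\Bigl(\frac{d}{dt}+V_M'\Bigr)\cdots\Bigl(\frac{d}{dt}+V_1'\Bigr)\frac{d}{dt},\qquad f'(0)=cf(0),
$$
an operator of order $M+1$ with white noise coefficients. At $M=1$ the measures $\mm_0,\mm_1$ are the scale and speed of \cite{RR1}, and $\G$ is the one-spiked operator of \cite{RR2}. At $\beta=2$, $c=\infty$ and integer $a_j$, the theorem and \cite{KZ} show that the spectrum of $\G$ is the determinantal Meijer $G$ process.

The proof also identifies the characteristic polynomial of $YY^\dagger$ with a polymer partition function. Up to a common factor, its coefficients are the partition functions of a log-gamma polymer \cite{Sep} on a cylinder, sorted by winding number. In the limit these become O'Connell-Yor polymers \cite{OY}.

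\subsection*{Riccati correspondence}

In place of the scalar Riccati diffusion of \cite{RR1,RR2} there is now one of dimension $M$. For $\lambda>0$, and with $q_0\equiv1$, consider
\begin{equation}\label{riccati}
dq_j=\sqrt{2/\beta}\;q_j\,(db_j-db_0)+\Bigl(\bigl(\tfrac2\beta-a_j\bigr)q_j+q_{j-1}+\lambda e^{-t}q_jq_M\Bigr)dt,\qquad 1\le j\le M.
\end{equation}

\begin{theorem}\label{thm:riccati}
Start \eqref{riccati} at time zero from $(1/c,0,\dots,0)$. Then
$$
\pr(\Lambda_0>\lambda)=\pr(\,q\mbox{ does not explode in finite time}\,).
$$
\end{theorem}

For $M=1$ the process $1/q_1$ is the one in \cite{RR2}, and the backward equation of \eqref{riccati} extends the PDE found there.

\subsection*{Long products}

Now let $M$ grow. The relevant measure of length is $\sum_j1/n_j$, which is $(M+1)/N$ for square factors. For $\tau>0$, $\varpi\ge0$ and a standard Brownian motion $b$, define
\begin{equation}\label{D}
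\begin{gathered}
\ww(ds)=\exp\Bigl(-s+\sqrt{2/\beta}\,\bigl(b(s+\tau)-b(s)\bigr)-\tau/\beta\Bigr)\,\bigl(ds+\varpi\,\delta_0(ds)\bigr),\\
(\D f)(t)=\int_{[0,t]}f(s+\tau)\,\ww(ds).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:critical}
Let $\beta>0$. Almost surely $\D$ is a compact operator on bounded functions, with nonzero eigenvalues $\Xi_0\ge\Xi_1\ge\cdots>0$ satisfying
\begin{equation}\label{rods}
\prod_{k\ge0}(1+z\,\Xi_k)=\sum_{k\ge0}z^k\int_{s_{j+1}-s_j>\tau}\ww(ds_1)\cdots\ww(ds_k).
\end{equation}
If $N=\min_jn_j\to\infty$, $\sum_{j=0}^M1/n_j\to\tau$ and $\sigma/n_0\to\varpi$, then the points $\lambda_j/(n_0n_1\cdots n_M)$, in decreasing order, converge to $\{\Xi_k\}$ in finite dimensional distributions.
\end{theorem}

Without a spike, the eigenvalue problem is the delay equation $\Xi f'(s)\,ds=f(s+\tau)\ww(ds)$ with $f(0)=0$. At $\beta=2$ the points $\log\Xi_k$ are, up to a shift, the critical process of \cite{ABK,LWW}. At $\beta=1$ they are its real counterpart.

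Below the critical length the Stochastic Airy Operator returns. As in \cite{RRV}, $TW_\beta$ denotes minus the ground state energy of $-\frac{d^2}{dy^2}+y+\frac{2}{\sqrt\beta}b'(y)$ on the half-line with Dirichlet condition.

\begin{theorem}\label{thm:TW}
Let $\beta>0$, $\sigma=1$ and $n_0=\dots=n_M=N$. For any sequence $M=M(N)\ge1$ with $M/N\to0$,
$$
\frac{(2M+2)^{1/3}N^{2/3}}{M}\,\log\left(\frac{M^M\,\lambda_{max}}{(M+1)^{M+1}N^M}\right)\ \Rightarrow\ TW_\beta .
$$
\end{theorem}

By Theorem \ref{thm:critical}, the condition $M/N\to0$ cannot be replaced by a bound on $M/N$: the law of $\log\Xi_0$ takes over. Theorems \ref{thm:hard} and \ref{thm:critical} are proved together in Section \ref{sec:limits}, Theorem \ref{thm:riccati} in Section \ref{sec:riccati}, and Theorem \ref{thm:TW} in Section \ref{sec:TW}. We do not treat spikes of higher rank or the bulk of the spectrum.

\section{The matrix model}\label{sec:model}

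Throughout we write $\kappa=\beta/2$, so that $\gamma_i$ has density proportional to $\gamma^{\kappa\theta_i-1}e^{-\kappa\gamma}$. Set $\alpha_k=0$ for $k\notin[1,L]$, and let $P_k$ be the sum \eqref{P} restricted to $i_1\ge k$. Then $P_k=P$ for $k\le1$, $P_k=1$ for $k>L$, and for all $k\in\ZZ$,
\begin{equation}\label{rec}
P_k(z)=P_{k+1}(z)+z\alpha_kP_{k+K}(z).
\end{equation}
In terms of $r_k=P_k/P_{k+1}$ this reads
\begin{equation}\label{rrec}
r_k=1+\frac{z\alpha_k}{r_{k+1}\cdots r_{k+M}}.
\end{equation}

\subsection{Zeros and spectral weights}

We have $(N-1)K<L\le NK$, with $L=(N-1)K+1$ exactly when $n_0=N$. So $P_1$ has degree $N$, while $P_2$ has degree $N-1$ if $n_0=N$ and degree $N$ otherwise. Let $\mathcal I=\{1,\dots,N\}$ in the first case. In the second case let $\mathcal I=\{0,1,\dots,N\}$ and $\lambda_0=0$.

\begin{lemma}\label{lem:zeros}
For all positive $\alpha_1,\dots,\alpha_L$ the zeros $-1/\lambda_j$ of $P_1$ are real and negative. For Lebesgue almost every $\alpha$ they are simple, and
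\begin{equation}\label{weights}
\frac{P_2(z)}{P_1(z)}=\sum_{j\in\mathcal I}\frac{w_j}{1+z\lambda_j},\qquad w_j>0,\quad\sum_{j\in\mathcal I}w_j=1 .
\end{equation}
\end{lemma}

The first claim is a case of the theorem of Chudnovsky and Seymour \cite{CS}, but a direct proof is short.

\begin{proof}
Let $\mathrm{Im}\,z>0$. We show by downward induction that $r_k\ne0$, and that $\phi_k=\arg r_k$ satisfies $\phi_k\ge0$ and $\phi_k+\dots+\phi_{k+M}<\arg z$. This is clear for $k>L$. For $1\le k\le L$, \eqref{rrec} shows that $r_k-1$ has argument $\arg z-\phi_{k+1}-\dots-\phi_{k+M}\in(0,\pi)$. Then $\phi_k$ lies strictly between zero and this angle, which completes the step. So $P_1=r_1\cdots r_L$ has no zeros off the real line, and its coefficients are positive. Also $P_2/P_1=1/r_1$ maps the upper half-plane to the lower one, so its poles are simple with positive residues.

It remains to see that the resultant of $P_1$ and $P_2$, a polynomial in $\alpha$, is not identically zero. Take $\alpha_k=\delta^k$ with $\delta\downarrow0$. By the Newton polygon, the zeros of $P_1$ are of order $\delta^{-1},\delta^{-1-K},\dots$ and those of $P_2$ are of order $\delta^{-2},\delta^{-2-K},\dots$. These differ since $K\ge2$.
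\end{proof}

\subsection{An isospectral change of variables}

Fix $u>0$. In this subsection $p_k=P_k(u)$, and $r_k=p_k/p_{k+1}$ is evaluated at $u$. Note that $r_k=1$ for $k\notin[1,L]$. Define
\begin{equation}\label{map}
\tilde\gamma_i=\gamma_i\,\frac{r_{i-M}}{r_{i+1}},\qquad 1\le i<L+M,
\end{equation}
and mark with a tilde every quantity computed from $\tilde\gamma$. Maps of this kind are known as integrable discretizations of the Bogoyavlensky lattices, see \cite{Sur}. We need only the following four properties.

\begin{lemma}\label{lem:map}
(i) The map $\gamma\mapsto\tilde\gamma$ is a diffeomorphism of $(0,\infty)^{L+M-1}$ preserving $\prod d\gamma_i/\gamma_i$.

(ii) $\sum_i\tilde\gamma_i=\sum_i\gamma_i$.

(iii) $\prod_i(\tilde\gamma_i/\gamma_i)^{\theta_i}=p_1^{-1}(p_1/p_2)^{n_0}$.

(iv) $\tilde P_1=P_1$, and whenever \eqref{weights} holds, $\tilde w_j=\dfrac{p_1}{p_2}\,\dfrac{w_j}{1+u\lambda_j}$.
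\end{lemma}

\begin{proof}
(i) By \eqref{rrec} and \eqref{map}, for $1\le k\le L$,
\begin{equation}\label{twoalphas}
u\alpha_k=(r_k-1)\,r_{k+1}\cdots r_{k+M},\qquad u\tilde\alpha_k=(r_k-1)\,r_{k-M}\cdots r_{k-1}.
\end{equation}
So $(\log\alpha_k)$ and $(\log\tilde\alpha_k)$ are both triangular functions of $(\log(r_k-1))\in\RR^L$, with ones on the diagonal of the Jacobian. Hence $\log\alpha\mapsto\log\tilde\alpha$ is a volume preserving diffeomorphism of $\RR^L$. The logarithms of $\alpha_1,\dots,\alpha_L,\gamma_{L+1},\dots,\gamma_{L+M-1}$ are a unimodular linear function of $\log\gamma$. On the last $M-1$ of these coordinates, \eqref{map} is a translation depending only on $\alpha$. This proves (i).

(ii) Put $I_i=u\gamma_i\cdots\gamma_{i+M}/(r_{i+1}\cdots r_{i+M+1})$ for $1\le i<L$, and $I_i=0$ otherwise. By \eqref{rrec},
$$
\tilde\gamma_i-\gamma_i=\frac{\gamma_i(r_{i-M}-1)}{r_{i+1}}-\frac{\gamma_i(r_{i+1}-1)}{r_{i+1}}=I_{i-M}-I_i ,
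$$
and the sum over $1\le i<L+M$ vanishes.

(iii) For $2\le k\le L$ the exponent of $r_k$ in the product is $\theta_{k+M}-\theta_{k-1}=-1$. The exponent of $r_1$ is $\theta_{K}=n_0-1$. At $k=L$ we have used $\theta_{L+M}=0$. Finally, $r_1\cdots r_L=p_1$.

(iv) For $k\ge1$ define a polynomial $Q_k$ by
$$
(z-u)Q_k(z)=z\,\frac{p_{k-M}}{p_k}\,P_k(z)-uP_{k-M}(z).
$$
If $k>L$, then $P_k=1$ and $P_{k-M}$ has degree at most one, which gives $Q_k=1$. Using \eqref{rec} at index $k-M$ and then at index $k$, both at $z$ and at $u$, we get
\begin{align*}
(z-u)(Q_k-Q_{k+1})&=z\,p_{k-M}\Bigl(\frac{P_k}{p_k}-\frac{P_{k+1}}{p_{k+1}}\Bigr)
=\frac{z\,p_{k-M}\,\alpha_k}{p_kp_{k+1}}\bigl(zP_{k+K}\,p_{k+1}-uP_{k+1}\,p_{k+K}\bigr)\\
&=z\,\alpha_k\,\frac{p_{k-M}\,p_{k+K}}{p_k\,p_{k+1}}\,(z-u)\,Q_{k+K}.
\end{align*}
By \eqref{twoalphas}, the coefficient of $z(z-u)Q_{k+K}$ is $\tilde\alpha_k$. Therefore $Q_k=\tilde P_k$ for all $k\ge1$. Taking $k=1$ gives $\tilde P_1=P_1$. Taking $k=2$, and writing $m=P_2/P_1$, gives
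$$
\frac{\tilde P_2(z)}{P_1(z)}=\frac{z\,m(z)-u\,m(u)}{(z-u)\,m(u)}=\frac1{m(u)}\sum_{j\in\mathcal I}\frac{w_j}{(1+u\lambda_j)(1+z\lambda_j)}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:dirichlet}
Under \eqref{gamma}, the vector $(w_j)_{j\in\mathcal I}$ is independent of the ordered $\lambda_j$. It has the Dirichlet law with parameters $d_j=\kappa$ for $j\ge1$ and $d_0=\kappa(n_0-N)$.
\end{proposition}

\begin{proof}
The law of $\gamma$ has density proportional to $\prod\gamma_i^{\kappa\theta_i}e^{-\kappa\gamma_i}$ with respect to $\prod d\gamma_i/\gamma_i$. By (i)--(iii) of Lemma \ref{lem:map}, for any $F\ge0$,
$$
\ev F(\gamma)=\ev\bigl[F(\tilde\gamma)\,p_1^{-\kappa}(p_1/p_2)^{\kappa n_0}\bigr].
$$
Since $\sum d_j=\kappa n_0$ and $p_1=\prod(1+u\lambda_j)$, part (iv) shows that the factor multiplying $F(\tilde\gamma)$ is $\prod_j(\tilde w_j/w_j)^{d_j}$. Choosing $F=g(\lambda,w)\prod w_j^{-d_j}$, we obtain
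\begin{equation}\label{inv}
\ev\Bigl[g(\lambda,w)\prod w_j^{-d_j}\Bigr]=\ev\Bigl[g(\lambda,\tilde w)\prod w_j^{-d_j}\Bigr]\qquad\mbox{for all }g\ge0 .
\end{equation}

Identify the open simplex with the vector space $\RR^{\mathcal I}/\RR(1,\dots,1)$ through $w\mapsto\log w$. Then $w\mapsto\tilde w$ is translation by $v(u)=(-\log(1+u\lambda_j))_{j\in\mathcal I}$. By \eqref{inv}, for almost every $\lambda$ the Radon measure $\prod w_j^{-d_j}\,\pr(dw\,|\,\lambda)$ is invariant under translation by $v(u)$ for all rational $u>0$, and so for all $u>0$.

The functions $u\mapsto\lambda_j/(1+u\lambda_j)$, $1\le j\le N$, are linearly independent. Hence the vectors $v'(u)$ span the quotient space. By the inverse function theorem, the group generated by the $v(u)$ has nonempty interior, so it is the whole space. The measure above is therefore a multiple of Haar measure, which on the simplex has density $\prod w_j^{-1}$.
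\end{proof}

\subsection{Jack moments}

Two known identities are needed. For the first, let $x\in\RR^n$, let $w$ be Dirichlet$(\kappa,\dots,\kappa)$, and define $y\in\RR^{n-1}$ by
$$
\prod_{j=1}^{n-1}(1+zy_j)=\sum_{i=1}^nw_i\prod_{j\ne i}(1+zx_j).
$$
Then for partitions with at most $n$ parts,
\begin{equation}\label{OO}
\ev J_\mu(y)=\frac{J_\mu(1^{n-1})}{J_\mu(1^n)}\,J_\mu(x).
\end{equation}
For distinct $x_i$ the vector $y$ has the Dixon-Anderson density, and \eqref{OO} is the integral formula of Okounkov and Olshanski \cite{OO}. Both sides are polynomials in $x$, so it holds for all $x$.

For the second, let $\beta=1,2$ or $4$, let $X$ be an $m\times n$ Gaussian matrix, and let $B\ge0$ be deterministic. With $J_\mu$ evaluated on eigenvalues,
\begin{equation}\label{HSS}
\ev J_\mu(XBX^\dagger)=J_\mu(1^m)\,J_\mu(B).
\end{equation}
This is the classical Gaussian average of a zonal polynomial, see \cite{HSS} and \cite[Chapter VII]{Mac}.

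\begin{proof}[Proof of Theorem \ref{thm:model}]
The first assertion is contained in Lemma \ref{lem:zeros}.

For (b), we may assume that $\mu$ has at most $N$ parts, as otherwise both sides vanish. Let $R(n_0,\dots,n_M)$ be the left side of \eqref{jack} divided by the right side, and suppose that $\mu$ has at most $N-1$ parts for the moment. The polynomial $P_2$ has the law of $P_1$ for the dimensions $(n_1,\dots,n_M,n_0-1)$. Apply \eqref{OO} to the vector $x\in\RR^{n_0}$ made of $\lambda_1,\dots,\lambda_N$ and $n_0-N$ zeros. The Dirichlet weights of the zeros add up to one weight of parameter $\kappa(n_0-N)$, so Proposition \ref{prop:dirichlet} gives
$$
R(n_1,\dots,n_M,n_0-1)=R(n_0,n_1,\dots,n_M).
$$
This step is valid whenever the dimensions on both sides are at least the number of parts of $\mu$. After $K$ steps every dimension has dropped by one. Starting from larger dimensions, we conclude that for every $\mu$ with at most $N$ parts and all integers $t\ge0$,
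$$
R(n_0,\dots,n_M)=R(n_0+t,\dots,n_M+t).
$$

Now let $t\to\infty$, and write $p_k(\lambda)$ for the power sums. From \eqref{P},
$$
p_1(\lambda)=\sum_i\alpha_i,\qquad p_2(\lambda)=\sum_{|i-j|\le M}\alpha_i\alpha_j .
$$
In every $L^q$ we have $\gamma_i=\theta_i+O(\sqrt t)$ uniformly in $i$. Hence $p_1(\lambda)/t^{K}\to1$ and $p_2(\lambda)=O(t^{2K-1})$ in every $L^q$. For $k\ge2$ this gives $p_k(\lambda)\le p_2(\lambda)^{k/2}=o(t^{kK})$. Both sides of \eqref{jack} are thus asymptotic to $t^{K|\mu|}$, and $R=1$.

For (a), first take $\sigma=1$. Iterating \eqref{HSS} shows that the spectrum of $YY^\dagger$ also satisfies \eqref{jack}. The moments grow too fast to apply a standard determinacy criterion, so we first remove a scalar factor.

Split the indices of $\gamma$ into their $M$ classes modulo $M$. The class sums are independent gamma variables, and they are independent of the $\gamma_i$ divided by their class sums. Each $\alpha_i$ has exactly one factor from each class. So $\lambda$ is a product of $M$ independent gamma variables and an independent bounded vector. The same is true of the spectrum of $YY^\dagger$, on dividing each $X_j$ by its Hilbert-Schmidt norm.

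Choose $s$ larger than all $2M$ shape parameters involved. Each of these gamma variables is equal in law to a gamma variable of shape $s$ times an independent beta variable. The two spectra can therefore be written as $H\lambda'$ and $H\lambda''$, with the same scalar $H$, and with $\lambda',\lambda''$ bounded and independent of $H$. The $J_\mu$ are homogeneous and span the symmetric polynomials. So $\lambda'$ and $\lambda''$ have the same symmetric moments, and hence the same law as unordered $N$-tuples. This proves (a) for $\sigma=1$.

For general $\sigma$, \eqref{rec} gives $P^\sigma=P_1\,(\sigma+(1-\sigma)P_2/P_1)$. The rank one perturbation formula gives the same expression for the spiked matrix, with $P_1$ replaced by $\det(I+zYY^\dagger)$ and $P_2/P_1$ by $(I+zYY^\dagger)^{-1}_{11}$. The eigenvectors of $YY^\dagger$ are Haar distributed. So this resolvent entry has the form \eqref{weights}, with weights distributed as in Proposition \ref{prop:dirichlet} and independent of the spectrum.
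\end{proof}

\section{Operator limits}\label{sec:limits}

\subsection{A gas of intervals}

Both $\G$ and $\D$ are of the following type. Let $\nu$ be a finite measure on $\{(s,t):0\le s\le t<\infty\}$, thought of as a measure on intervals, and let $\|\nu\|$ be its mass. For bounded Borel functions $f$ on $[0,\infty)$ put
$$
(\KK_\nu f)(x)=\int\one_{s\le x}\,f(t)\,\nu(ds,dt),
$$
and define
\begin{equation}\label{Z}
Z_\nu(z)=1+\sum_{k\ge1}z^k\,\nu^{\otimes k}\bigl(t_1<s_2,\ t_2<s_3,\ \dots,\ t_{k-1}<s_k\bigr).
\end{equation}
Disjoint intervals can be ordered in only one way, so the $k$-th coefficient is at most $\|\nu\|^k/k!$.

\begin{lemma}\label{lem:gas}
(i) $\KK_\nu$ is compact, and $f=\Lambda\KK_\nu f$ has a nonzero solution if and only if $Z_\nu(-\Lambda)=0$.

(ii) Let $\nu_N\to\nu$ weakly, where each $Z_{\nu_N}$ is a polynomial with only negative zeros. Assume that $\nu(s=t)=0$, that the two marginals of $\nu$ have no common atom, and that $\nu(s>x)>0$ for all $x$. Then $Z_\nu(z)=\prod_{k\ge0}(1+z/\Lambda_k)$ for an infinite sequence $0<\Lambda_0\le\Lambda_1\le\cdots$, and for each $k$ the $k$-th zero of $Z_{\nu_N}$ converges to $-\Lambda_k$.
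\end{lemma}

\begin{proof}
(i) Partition $[0,\infty)$ into finitely many intervals on each of which $\nu(s\le x)$ varies by less than $\delta$. This approximates $\KK_\nu$ in norm by operators of finite rank.

With $C=\Lambda\int f(t)\,d\nu$, the eigenvalue equation reads
$$
f(x)=C-\Lambda\int\one_{s>x}f(t)\,d\nu.
$$
For given $C$, iteration shows that the unique bounded solution is $f(x)=C\,Z_{\nu|_{s>x}}(-\Lambda)$. For this $f$ we have $\Lambda\int f(t)\,d\nu=C(1-Z_\nu(-\Lambda))$. So the requirement is $CZ_\nu(-\Lambda)=0$. Since $f(x)\to C$ as $x\to\infty$, the solution is nonzero exactly when $C\neq0$.

(ii) The boundary of the set in \eqref{Z} is $\nu^{\otimes k}$-null. So the coefficients converge, and $Z_{\nu_N}\to Z_\nu$ locally uniformly. By Hurwitz's theorem the zeros $-\Lambda_k$ of $Z_\nu$ are negative, and they are the limits of those of $Z_{\nu_N}$. Also $\sum1/\Lambda_k\le\lim\|\nu_N\|<\infty$. Hadamard's theorem now gives $Z_\nu(z)=e^{gz}\prod(1+z/\Lambda_k)$ with $g$ real.

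Write $\nu=\nu'+\nu''$, where $\nu'$ is the restriction to $\{t-s\ge\delta,\ t\le1/\delta\}$. Then $Z_{\nu'}$ is a polynomial, and $1\le Z_\nu(x)\le Z_{\nu'}(x)e^{x\|\nu''\|}$ for $x>0$. As $\|\nu''\|\to0$ with $\delta$, we get $g=0$. By the last assumption all coefficients of $Z_\nu$ are positive, so there are infinitely many zeros.
\end{proof}

By Skorohod's representation, each limit theorem now reduces to the convergence in law of a random measure.

\subsection{The hard edge}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Here $L+M=NK$. We first expand $\prod_j(1+z/(N\lambda_j))$, whose $k$-th coefficient is $N^{-k}e_{N-k}/e_N$, with $e_k$ the coefficients of $P^\sigma$.

View the factor $\alpha_i$ as a jump from $i-1$ to $i+M$, which passes over the sites of $\gamma_i,\dots,\gamma_{i+M-1}$. A term of $e_{N-k}$ is then a path from $0$ to $NK$ with $N-k$ steps of size $K$ and $kK$ steps of size one. Its weight is $\prod_{i=1}^{NK-1}\gamma_i$ times the product of $1/\gamma_i$ over the interior sites it visits, with an extra $\sigma$ if the first step is long.

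Write the site $xK+j$ as $(x,j)$, with column $x$ and level $0\le j\le M$. A long step raises the column by one. A short step raises the level by one, or leads from $(x,M)$ to $(x+1,0)$. This is a log-gamma polymer on a cylinder, and the path winds $k$ times around it. The single term of $e_N$ stays on level zero.

For $0\le x<N$ set
$$
t_x=\log\frac{N}{N-x},\qquad U_j(x)=\prod_{y=1}^x\frac{\gamma_{y,0}}{\gamma_{y,j}},
$$
and let $\mm_j^N$ be the measure on the points $t_x$ with masses
$$
\mm_j^N(t_x)=\frac{U_j(x)}{\gamma_{x,j+1}\,U_{j+1}(x)}\quad(j<M),\qquad\mm_M^N(t_x)=\frac{U_M(x)}{N},
$$
except that $\mm_0^N(t_0)$ is multiplied by $1/\sigma$.

Divide the weight of a path by $N^ke_N$. Entering column $y$ on level $j$ contributes $\gamma_{y,0}/\gamma_{y,j}$, and rising to $(x,j+1)$ contributes $1/\gamma_{x,j+1}$. The quotient is therefore the product of $\mm_j^N(t_x)$ over the short steps, where $(x,j)$ is the site from which the step is taken. Within one winding the columns of these steps satisfy $x_0\le\dots\le x_M$, and the next winding starts in a column strictly beyond $x_M$. Thus
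$$
\prod_{j=1}^N\Bigl(1+\frac{z}{N\lambda_j}\Bigr)=Z_{\nu_N}(z),\qquad\nu_N=\sum_{x_0\le\dots\le x_M}\ \prod_{j=0}^M\mm_j^N(t_{x_j})\ \delta_{(t_{x_0},t_{x_M})}.
$$
Let $\nu$ be the image of $\mm_0\otimes\dots\otimes\mm_M$, restricted to $t_0<\dots<t_M$, under the map to $(t_0,t_M)$. Then $\KK_\nu=\G$. Once $\nu$ is known to be finite it meets the assumptions of Lemma \ref{lem:gas}, so it remains to prove this and that $\nu_N\Rightarrow\nu$.

With $n=N-y$ and $a_0=0$, the variable $\log\gamma_{y,j}$ has variance $\frac{2}{\beta n}+O(n^{-2})$ and fourth central moment $O(n^{-2})$. Moreover $\ev\log(\gamma_{y,0}/\gamma_{y,j})=-a_j/n+O(n^{-2})$, and $t_{y}-t_{y-1}=1/n+O(n^{-2})$. By the invariance principle, the processes $t_x\mapsto\log U_j(x)$ converge jointly to the $V_j$, uniformly on compacts. Also $\gamma_{x,j}/(N-x)\to1$ in probability, uniformly over $t_x\le T$. Finally $1/N=e^{-t_x}/(N-x)$ and $1/(\sigma\gamma_{0,1})\to1/c$. So the $\mm_j^N$ converge jointly to the $\mm_j$ on each $[0,T]$. Only $\mm_0$ can have an atom, so ties among the $t_j$ are negligible, and $\nu_N\Rightarrow\nu$ on $\{t\le T\}$.

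For the tail, fix $\delta>0$. The sum $\log U_j(x)+a_jt_x$ has bounded mean and variance $O(1+t_x)$. We apply Kolmogorov's inequality on dyadic ranges of $t_x$, along with the Chernoff bound $\pr(\gamma_i<\theta_i/C)\le(e/C)^{\kappa\theta_i}$. These show that with probability as close to one as we wish, for a suitable $C$ independent of $N$,
$$
|\log U_j(x)+a_jt_x|\le C+\delta t_x,\qquad\gamma_{x,j}\ge(N-x)/C\qquad\mbox{for all }x,j .
$$
Put $a_*=\min(0,a_1,\dots,a_M)>-1$. On this event the term of $\nu_N$ indexed by $x_0\le\dots\le x_M$ has mass at most
$$
C'\exp\bigl(-(1+a_*-2M\delta)\,t_{x_M}\bigr)\prod_{j=0}^M\frac1{N-x_j},
$$
times $1/\sigma$ if $x_0=0$. Since $1/(N\sigma)$ is bounded, summing out $x_0,\dots,x_{M-1}$ costs $O((1+t_{x_M})^M)$. For small $\delta$ it follows that $\nu_N(t>T)\le C''e^{-(1+a_*)T/2}$. The same estimate, based on $b_j(t)=o(t)$, shows that $\nu$ is finite.
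\end{proof}

\subsection{The critical regime}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $\Pi=n_0n_1\cdots n_M$ and $s_i=\sum_{k=0}^{i-1}1/\theta_k$. By \eqref{P}, $P^\sigma(z/\Pi)=Z_{\nu_N}(z)$ for
$$
\nu_N=\frac1\Pi\sum_{i=1}^L\sigma^{\one_{i=1}}\alpha_i\,\delta_{(s_i,s_{i+M})}.
$$
Let $\nu$ be the image of $\ww$ under $s\mapsto(s,s+\tau)$. It is finite, as $\ev\|\ww\|=1+\varpi$. It satisfies the assumptions of Lemma \ref{lem:gas}, $\KK_\nu=\D$, and $Z_\nu$ is the right side of \eqref{rods}. We show that $\nu_N\Rightarrow\nu$.

Since $\theta_{k+K}=\theta_k-1$,
$$
E_i:=\frac{\theta_{i-1}\cdots\theta_{i+M-1}}{\Pi}=\prod_{k=0}^{i-2}\Bigl(1-\frac1{\theta_k}\Bigr),\qquad
\frac{\alpha_i}{\Pi}=(s_i-s_{i-1})\,E_i\prod_{k=i}^{i+M-1}\frac{\gamma_k}{\theta_k}.
$$
Any $K$ consecutive terms $1/\theta_k$ add up to at least $\sum_j1/n_j$. So the indices with $s_i$ bounded involve only a bounded number of passes through the dimensions, and for these $\theta_i=n_{(i\bmod K)}-O(1)$. Uniformly over $s_i\le T$ we then have
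$$
s_i-s_{i-1}\to0,\qquad s_{i+M}-s_i\to\tau,\qquad E_ie^{s_i}\to1 .
$$
The variable $\log(\gamma_k/\theta_k)$ has mean $-\frac1{\beta\theta_k}+O(\theta_k^{-2})$, variance $\frac2{\beta\theta_k}+O(\theta_k^{-2})$ and fourth moment $O(\theta_k^{-2})$. Its partial sums, in the time $s_i$, converge to $\sqrt{2/\beta}\,b(s)-s/\beta$. Hence $\nu_N\Rightarrow\nu$ on $\{s\le T\}$. The atom comes from $i=1$, for which $\sigma(s_1-s_0)=\sigma/n_0\to\varpi$.

Finally, $\ev\alpha_i/\Pi=E_i-E_{i+1}$ telescopes, and $E_i\le e^{-s_{i-1}}$. So $\ev\,\nu_N(s>T)\le e^{1-T}$ for $T>1$.
\end{proof}

\section{Riccati correspondence}\label{sec:riccati}

\begin{proof}[Proof of Theorem \ref{thm:riccati}]
Let $\nu$ be the hard edge measure, and $\nu^T$ its restriction to $\{t\le T\}$. Expanding in $\lambda$ shows that $Z_{\nu^T}(-\lambda)=y_0(T)$, where
$$
y_0(T)=1-\lambda\int_0^Ty_M\,d\mm_M,\qquad y_j(T)=\int_{[0,T]}y_{j-1}\,d\mm_{j-1}\quad(1\le j\le M).
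$$
Up to the first zero of $y_0$, put $q_j=e^{V_j}y_j/y_0$. By \eqref{measures} and It\^o's formula, $q$ solves \eqref{riccati} with the stated initial value. While $y_0>0$ the other $y_j$ are strictly increasing. So $q$ explodes exactly when $y_0$ first vanishes.

Let $\rho(T)$ be the spectral radius of the positive compact operator $\KK_{\nu^T}$, for $0\le T\le\infty$. It is nondecreasing in $T$, with $\rho(0)=0$ and $\rho(\infty)=1/\Lambda_0$. By Lemma \ref{lem:gas}(i), $1/\rho(T)$ is the least modulus of a zero of $Z_{\nu^T}$. Thus $\rho$ is continuous, by Hurwitz's theorem. When $\rho(T)>0$ it is an eigenvalue, by the Krein-Rutman theorem.

If $\lambda<\Lambda_0$, it follows that $y_0$ never vanishes. If $\lambda>\Lambda_0$, then $\rho(T)=1/\lambda$ for some finite $T$, and $y_0(T)=0$.

It remains to check that $\pr(\Lambda_0=\lambda)=0$. Write $b_0(t)=\hat b_0(t)+g\,(1-e^{-t})$, where $g$ is a nondegenerate Gaussian independent of $\hat b_0$. This is possible because $1-e^{-t}$ is in the Cameron-Martin space. The measure $\nu$ depends on $g$ only through the density $\exp(-\sqrt{2/\beta}\,g\,(e^{-s}-e^{-t}))$. So $Z_\nu(-\lambda)$ is an entire function of $g$ which tends to one as $g\to+\infty$. It therefore vanishes for only countably many $g$.
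\end{proof}

\section{The Tracy-Widom limit}\label{sec:TW}

We follow the variational method of \c{}\!\!\cite{RRV}. The new difficulty is that $A$ is not symmetric, so its Perron root is bounded from the two sides by different means. Here $\theta_k=N-\lfloor k/K\rfloor$. Set
$$
\ell=(K^2N/2)^{1/3},\qquad h=\frac M\ell,\qquad\eps=\frac{K}{2M}\,h^2=\frac{M\ell}{KN}=\frac{M}{(2K)^{1/3}N^{2/3}}.
$$
Then $\eps\to0$, $h\asymp\eps^{1/2}$ and $M/N\asymp\eps^{3/2}$. We also write
$$
\Delta=\log\frac{M^M\lambda_{max}}{K^KN^M},\qquad\xi_k=\log\frac{\gamma_k}N,\qquad\eta_i=\xi_i+\dots+\xi_{i+M-1},\qquad y_i=\frac{i-1}\ell .
$$
The claim is that $\Delta/\eps\Rightarrow TW_\beta$.

Let $W=\frac2{\sqrt\beta}b$. By \cite{RRV}, $TW_\beta$ has the law of $-\inf\mathcal Q(\varphi)$ over $\varphi\in C_c^\infty(0,\infty)$ with $\|\varphi\|_2=1$, where
$$
\mathcal Q(\varphi)=\int\varphi'^2+y\varphi^2+2W\varphi\varphi'=\int\varphi'^2+(y-\bar W')\varphi^2+2(W-\bar W)\varphi\varphi' .
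$$
A bar denotes linear interpolation between the integers. Almost surely $|\bar W'|+|W-\bar W|\le C(1+y)^{1/3}$. So the second expression extends continuously to the space $L^*$ of functions with $\varphi(0)=0$ and $\int\varphi'^2+(1+y)\varphi^2<\infty$. Since $C_c^\infty(0,\infty)$ is dense in $L^*$, the infimum is unchanged.

\subsection{The potential}

Put $y_*=\eps^{-1/3}$ and $v(y)=\min(y,y_*/20)$. Define
$$
W_N(y)=\frac h\eps\sum_{1\le k\le\ell\min(y,y_*)}(\xi_k-\ev\xi_k),\qquad\nabla W_N(y)=\frac{W_N(y+h)-W_N(y)}h .
$$

\begin{lemma}\label{lem:pot}
Every subsequence has a further subsequence along which the models can be coupled with $W$ so that, almost surely:

(i) $W_N\to W$ locally uniformly, and $|\bar W_N'|+|W_N-\bar W_N|\le C(1+v)^{1/3}$ for a finite $C$ independent of $N$;

(ii) $\eta_i/\eps=-y_i+\nabla W_N(y_i)+o(1)$, uniformly over bounded $y_i$;

(iii) $(e^{\eta_i}-1)/\eps\le-v(y_i)+\nabla W_N(y_i)+o(1)$, uniformly over $1\le i\le L$.
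\end{lemma}

\begin{proof}
It is enough to prove the corresponding statements in law, with a tight $C$, and apply Skorohod's theorem.

For $k\le\ell y_*$ we have $\theta_k\sim N$. So $\xi_k$ has variance $(2+o(1))/(\beta N)$, and $p$-th central moment $O(N^{-p/2})$. Since $(h/\eps)^2\,2\ell/(\beta N)=4/\beta$, we get $W_N\Rightarrow W$. By Doob's inequality, the oscillation of $W_N$ on $[j,j+1]$ has bounded fourth moment. As $\sum j^{-4/3}<\infty$, these oscillations are all at most $C(1+j)^{1/3}$ with a tight $C$. They vanish for $j\ge y_*$. This gives (i).

Next, $\ev\xi_k=\log(\theta_k/N)+O(1/\theta_k)$, and $\ev\xi_k\le\log(\theta_k/N)$ by Jensen's inequality. Hence $\ev\eta_i\le-\eps y_i+o(\eps)$ for all $i$, with equality for bounded $y_i$. If $y_i\le y_*/2$, then $\eta_i=\ev\eta_i+\eps\nabla W_N(y_i)$. This gives (ii).

For (iii), call $\{k:\lfloor k/K\rfloor=j\}$ block $j$. There are $O(\eps^{-5/6})$ blocks below $\ell y_*$. On each one, the largest partial sum of the $\xi_k-\ev\xi_k$ has $L^{12}$ norm $O(\eps^{3/4})$. Since $\frac34-\frac5{72}>\frac23$,
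\begin{equation}\label{small}
\max_i|\eps\nabla W_N(y_i)|=o(\eps^{2/3})=o(\eps y_*)\quad\mbox{in probability}.
\end{equation}
Now let $i$ lie in block $j$, with $y_i>y_*/2$, and take $s=\lfloor\kappa j/2\rfloor$. For $k\ge jK$,
$$
\ev\gamma_k^s=\prod_{m=0}^{s-1}(\theta_k+m/\kappa)\le(N-j/2)^s,\qquad\mbox{so}\quad\ev e^{s(\xi_k+j/2N)}\le1 .
$$
The range of summation in $\eta_i$ is made of at most two initial or terminal segments of blocks $j$ and $j+1$. By the maximal inequality for positive supermartingales, the sum of $\xi_k+j/2N$ over every such segment is at most $jM/8N$, except with probability $4e^{-sjM/8N}$. Outside that event, $\eta_i\le-jM/4N\le-\eps y_*/9$.

The exceptional probabilities are at most $4\exp(-c\,j^2\eps^{3/2})$, and their sum over $j\ge c\,\eps^{-5/6}$ tends to zero. Together with \eqref{small}, this shows that with probability tending to one,
$$
\eta_i\le\eps\bigl(-v(y_i)+\nabla W_N(y_i)+o(1)\bigr)\quad\mbox{for all }i.
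$$
The right side is $O(\eps^{2/3})$, so its square is $o(\eps)$. Exponentiating gives (iii).
\end{proof}

We work on this coupling from now on, and show that $\Delta/\eps\to-\inf\mathcal Q$.

\subsection{Lower bound}

The matrix $A$ is nonnegative and irreducible, with Perron root $\lambda_{max}^{1/K}$ and positive eigenvector $f$. We use the easy half of the Donsker-Varadhan formula.

Take $m_i\ge0$, supported on $[1,L]$, with $\sum m_i=1$. Send a flow $m_i$ around the cycle $i\to i+M\to i+M-1\to\dots\to i$. The flow out of $i$ is then $m_i$ upward and $D_i=m_{i-M}+\dots+m_{i-1}$ downward. Put $S_i=m_i+D_i$, so that $\sum S_i=K$. By concavity of the logarithm, the eigenvalue equation at $i$ gives
$$
S_i\log\lambda_{max}^{1/K}\ \ge\ m_i\log\frac{\alpha_if_{i+M}S_i}{f_i\,m_i}+D_i\log\frac{f_{i-1}S_i}{f_i\,D_i}.
$$
On summing over $i$ the terms in $f$ cancel, because flow is conserved at each site. What remains is
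\begin{equation}\label{DV}
\Delta\ge\sum_im_i\eta_i-\sum_iS_i\,H(m_i/S_i),\qquad H(p)=p\log(Kp)+(1-p)\log\frac{K(1-p)}M .
\end{equation}

Fix $\varphi\in C_c^\infty(0,R)$ with $\|\varphi\|_2=1$. Put $\delta=h^{3/4}$ and $\psi=\varphi^2+\delta^2$. Choose $m_i=c_N\psi(y_i)/\ell$ for $1\le i\le R\ell$, and $m_i=0$ otherwise. The normalizing constant $c_N$ tends to one. By Lemma \ref{lem:pot}(ii) and summation by parts,
$$
\frac1\eps\sum_im_i\eta_i\to-\int y\varphi^2-2\int W\varphi\varphi' .
$$

For $M<i\le R\ell$, Taylor's formula gives
$$
\rho_i:=\frac{Km_i}{S_i}-1=(1+o(1))\,\frac{\frac h2\psi'(y_i)+O(h^2)}{\psi(y_i)}=O(h/\delta)\to0 ,
$$
where we used $\psi'^2\le4\varphi'^2\psi$. Expanding $H$ at its minimum $1/K$ gives $S_iH(m_i/S_i)=(1+o(1))\frac K{2M}m_i\rho_i^2$, uniformly in $M$. These indices therefore contribute at most $\eps(\int\varphi'^2+o(1))$ to the last sum in \eqref{DV}.

At the remaining indices, all nonzero masses involved equal $m=c_N\delta^2/\ell$. The term is at most $m(1+\log(K/i))$ for $i\le M$, and at most $m$ for each of the $M$ indices just beyond $R\ell$. In total this is $O(Km)=O(h^{5/2})=o(\eps)$. Thus
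\begin{equation}\label{lower}
\liminf\Delta/\eps\ \ge\ -\inf\mathcal Q .
\end{equation}

\subsection{Upper bound}

Let $A'$ have entries $A'_{i+1,i}=M/K$ and $A'_{i,i+M}=e^{\eta_i-\Delta}/K$. Each cycle of $A'$ has $1/\lambda_{max}$ times the weight of the same cycle of $A$, so $A'$ has Perron root one. Let $f\ge0$ be its eigenvector, with $\sum f_i^2=1$, extended by zero to $\ZZ$. The identity $\langle f,A'f\rangle=1$ can be written as
$$
e^\Delta-1+e^\Delta\,\frac M2\sum_i(f_{i+1}-f_i)^2+\frac12\sum_i(f_{i+M}-f_i)^2=\sum_{i=1}^L(e^{\eta_i}-1)f_if_{i+M}.
$$
We have $\sum(f_{i+M}-f_i)^2\le M^2\sum(f_{i+1}-f_i)^2$ and $e^\Delta-1\ge\Delta$. Also $e^\Delta\ge1-o(1)$, by \eqref{lower}. Using Lemma \ref{lem:pot}(iii),
$$
-\frac\Delta\eps+o(1)\ \ge\ \frac{1-o(1)}{h^2}\sum_i(f_{i+M}-f_i)^2+\sum_{i\ge1}\bigl(v(y_i)-\nabla W_N(y_i)\bigr)f_if_{i+M}.
$$

The quadratic form on the right splits over the residue classes modulo $M$, and on each class it is tridiagonal. So the inequality still holds when $f$ is replaced by its normalized restriction to a suitable class. The points $y_i$ of that class form a grid of mesh $h$. Let $F=F_N\ge0$ interpolate the values $h^{-1/2}f_i$ linearly on this grid. Then $F=0$ on $(-\infty,-h]$ and $h\sum_yF(y)^2=1$. Splitting off $\bar W_N$ and summing by parts, the right side becomes
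\begin{equation}\label{form}
\begin{split}
(1-o(1))\int F'^2&+h\sum_y\bigl(v(y)-\nabla\bar W_N(y)\bigr)F(y)F(y+h)\\
&+\sum_y(W_N-\bar W_N)(y)\,F(y)\bigl(F(y+h)-F(y-h)\bigr),
\end{split}
\end{equation}
with sums over the grid points $y\ge0$.

Put $\mathcal E=\int F'^2+h\sum vF^2$. We have $F(y)F(y+h)\ge\frac12F(y)^2-\frac12(F(y+h)-F(y))^2$ and $h^2\max v\to0$. So the kinetic term and the term in $v$ add up to at least $\mathcal E/3$ for large $N$. By Lemma \ref{lem:pot}(i) and the Cauchy-Schwarz inequality, the two noise terms are $O((1+\mathcal E)^{5/6})$. Their parts over $y>R$ are $O(R^{-1/6}(1+\mathcal E))$, for fixed $R$ and large $N$.

By \eqref{lower}, the quantity \eqref{form} is bounded above. Hence $\mathcal E$ is bounded. Along a subsequence, $F_N$ then converges weakly in $H^1(\RR)$, locally uniformly, and in $L^2$, to some $\varphi\in L^*$ with $\|\varphi\|_2=1$. The noise terms converge on each $[0,R]$, and their tails are uniformly small. The other two terms are nonnegative and lower semicontinuous. So the lower limit of \eqref{form} is at least $\mathcal Q(\varphi)$, which gives
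$$
\limsup\Delta/\eps\le-\inf\mathcal Q .
$$
Together with \eqref{lower}, this proves Theorem \ref{thm:TW}. \qed

\end{document}
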